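\documentclass[12pt]{amsart}
\usepackage[margin=75pt]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Polynomial orbits of analytic skew products and time changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a mixing dynamical system in which every orbit is equidistributed along every non-constant integer polynomial. The example is Fayad's analytic time change of a linear flow on $\T^3$. The same conclusion holds for all uniquely ergodic analytic skew products on $\T^2$, and for all ergodic time-one maps of analytic time changes of irrational linear flows on $\T^2$. For weakly mixing systems, a result of this kind was previously available only along the squares and under a strong rigidity assumption. We also show that no finite smoothness suffices: along the $k$th powers the conclusion fails for some skew products of class $C^{k-2}$.
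\end{abstract}
\maketitle

\section*{Introduction}

Consider a uniquely ergodic homeomorphism $T$ of a compact metric space, with invariant measure $\mu$, and a non-constant polynomial $P\in\Z[n]$. By a theorem of Bourgain \cite{Bo}, for continuous $f$ the averages
\begin{equation}\label{eq:avg}
\frac1N\sum_{n\le N}f(T^{P(n)}z)
\end{equation}
converge for $\mu$-almost every $z$. This says nothing about a given point $z$. We say that $T$ \emph{has equidistributed polynomial orbits} if, for all such $P$ and $f$, the averages \eqref{eq:avg} tend to $\int f\,d\mu$ uniformly in $z$. Unique ergodicity of all powers of $T$ does not imply this, as shown by Pavlov \cite{Pa} and by Kanigowski, Lema\'nczyk and Radziwi{\l}{\l} \cite{KLR}. Convergence at every point is known for:
\begin{itemize}
\item rotations (Weyl \cite{We}),
\item nilsystems (Leibman \cite{Le}, made quantitative by Green and Tao \cite{GT}),
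\item certain very rigid systems, when $P(n)=n^2$ (Kasprzak \cite{Kas}).
\end{itemize}

The proofs in the first two cases rely on generalized eigenfunctions, which weakly mixing systems do not have. Kasprzak's theorem gave the first weakly mixing examples. It assumes that $T^{tq_j}$ is uniformly close to the identity for all $t<q_{j+1}^{4/5}$, along a suitable sequence $(q_j)$. This rules out mixing, and he points out that the analogous hypothesis in degrees above three would be too strong for any non-trivial system. For higher powers he obtains convergence along a subsequence of $N$.

Among mixing systems, the model problem is the conjecture of Margulis and Shah on horocycle flows \cite{Sh}. There one has equidistribution at times $n^{1+\delta}$ for small $\delta$ \cite{Ve} and, in the non-compact case, density at times $n^{2-\delta}$ \cite{KR}. We know of no published example of a weakly mixing system whose orbits all equidistribute along a polynomial of degree at least three, nor of a mixing one even for the squares.

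We obtain such examples, for all polynomials at once, by treating two classical families. The first is the family for which a prime number theorem was proved in \cite{KLR}.

\begin{theorem}\label{thm:skew}
Let $\alpha$ be irrational and let $g:\T\to\R$ be real-analytic. If the map $T(x,y)=(x+\alpha,y+g(x))$ of $\T^2$ is uniquely ergodic, then it has equidistributed polynomial orbits.
\end{theorem}

The second family consists of time changes. Let $\omega\in\R^d$ have rationally independent coordinates and let $\phi:\T^d\to(0,\infty)$ be real-analytic. The flow $\dot z=\omega/\phi(z)$ is uniquely ergodic, with invariant measure $\mu$ proportional to $\phi(z)\,dz$. We say that $(\omega,\phi)$ has \emph{isolated resonances} if, for every $C\ge1$ and all sufficiently large $N$, the vectors $m\in\Z^d$ with
\begin{equation}\label{eq:res}
\widehat\phi(m)\ne0,\qquad |m|\le C\log N,\qquad N^{-C}\le|m\cdot\omega|\le N^{-1/C}
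\end{equation}
lie on one line through the origin. This is automatic for $d=2$. Indeed, the determinant of two such vectors is an integer of size $O(N^{-1/C}\log N)$.

\begin{theorem}\label{thm:flow}
Suppose that $d=2$, or more generally that $(\omega,\phi)$ has isolated resonances. If the time-one map $T$ of the flow $\dot z=\omega/\phi(z)$ is ergodic for $\mu$, then it has equidistributed polynomial orbits.
\end{theorem}

For $d=2$ the theorem covers every weakly mixing analytic time change; see \cite{Fa1} for their existence. For $d=3$ it covers the mixing flows of Fayad \cite{Fa2}, and this gives our main application.

\begin{corollary}\label{cor:mix}
There is a real-analytic diffeomorphism of $\T^3$ which is mixing for a measure with positive analytic density and has equidistributed polynomial orbits.
\end{corollary}

The strategy comes from \cite{KLR}. There a long piece of orbit is replaced by a sequence of low complexity together with a polynomial phase, Nazarov's inequality \cite{Na} shows that the phase is rarely degenerate, and the sparse average is compared with ordinary ergodic averages at a smaller scale.

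For primes one can work on intervals of time on which the phase is a polynomial. The values of $P$ are too sparse for this, since such an interval may contain at most one of them. We work instead on arithmetic progressions in the variable $n$, chosen so that the resonant angle moves slowly but still travels a distance comparable to one. The oscillation of the ergodic sums, which destroys rigidity, then produces cancellation. When there is little oscillation we use the circle method to pass to a shorter polynomial average. Neither step asks that a power of $T$ be close to the identity.

The counterexamples of \cite{KLR} are continuous skew products. The next theorem shows that the regularity needed in Theorem~\ref{thm:skew} grows with the degree of $P$.

\begin{theorem}\label{thm:counter}
For each $k\ge2$ there are an irrational $\alpha$ and $g\in C^{k-2}(\T)$ such that $T(x,y)=(x+\alpha,y+g(x))$ is uniquely ergodic and $(T^{n^k}(0,0))_{n\ge1}$ is not equidistributed.
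\end{theorem}

We do not know whether Theorem~\ref{thm:skew} holds for $g\in C^\infty(\T)$, or whether the condition on resonances can be dropped when $d\ge3$. We also do not treat the analogue of Corollary~\ref{cor:mix} for primes, which was asked for in \cite[Problem 1.4]{Kan}.

\section{Outline of the proof}

Let $k$ be the degree of $P$, let $f$ have mean zero, and put
$$\Delta(N)=\sup_z\Big|\frac1N\sum_{n\le N}f(T^{P(n)}z)\Big|.$$
For times $t$ up to a power of $N$ we show that
$$f(T^tz)\approx F\big(w+t\gamma+\Psi(\theta t)\xi\big).$$
Here $F$ is a function on the torus whose derivatives are $N^{o(1)}$, and $\Psi$ is a periodic function, holomorphic in a strip whose width tends to infinity. The argument depends on the \emph{amplitude}, which measures how far $\Psi(\theta t)$ is from being linear for $|t|\ll N^k$.

\subsection{Large amplitude}
Suppose that the amplitude exceeds a small power of $N$. We split $[1,N]$ into progressions on each of which $\Psi(\theta P(n))$ is an analytic function with a large derivative of order greater than $k$. An inequality of Remez type shows that this derivative is large on most of the progression. Weyl's inequality then makes the average almost invariant under translation of $F$ in the direction $\xi$, and hence small.

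\subsection{Small amplitude}
Otherwise $f(T^tz)$ is close to a trigonometric polynomial with few terms. Its major arc frequencies have a small common denominator $q$, and we may replace $P(n)$ by $P(ql)+P(n')$ with $n'$ in a much shorter range. This bounds the average by $\Delta(N')$, up to a power-saving error, for any $N'\in[N^{1/4},N^{1/2}]$.

\subsection{Conclusion}
The two cases together reduce the theorems to $\liminf\Delta(N)=0$. If a large amplitude occurs infinitely often, this follows from the first case. If it does not, we expand the distribution of $P(n)$ in a truncated singular series and remove the large denominators dyadically. What remains is an ordinary ergodic average with a periodic weight.

\subsection*{Plan of the paper}
Section~\ref{sec:model} constructs the approximation. Section~\ref{sec:nt} contains the number theoretic lemmas, Sections~\ref{sec:large} and~\ref{sec:small} treat the two cases, and Section~\ref{sec:proof} completes the proofs. Theorem~\ref{thm:counter} is proved in Section~\ref{sec:counter}.

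\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. The symbol $\E$ denotes an average over a finite set; $\E_{n\le N}$ is over the integers $1\le n\le N$. For a real periodic function, $\osc\Psi=\max_\R\Psi-\min_\R\Psi$. Asymptotic notation refers to $N\to\infty$, possibly along a subsequence. It may depend on $T$, $f$, $P$ and on parameters declared fixed, but it is always uniform in the initial point $z$.

\part{The structure of orbits}

\section{Approximation of analytic cocycles}\label{sec:model}

By density and Weyl's theorem, it suffices to prove Theorems~\ref{thm:skew} and~\ref{thm:flow} for the following pairs $(T,f)$.
\begin{enumerate}
\item[(a)] $T$ is as in Theorem~\ref{thm:skew}, $d=2$, and $f(x,y)=e(l_1x+l_2y)$ with integers $l_1$ and $l_2\ne0$.
\item[(b)] $T$ is as in Theorem~\ref{thm:flow}, $f\in C^\infty(\T^d)$ and $\int f\phi=0$. After dividing $\omega$ and $\phi$ by the same constant, which preserves isolated resonances, we assume $\int\phi=1$.
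\end{enumerate}
We fix such a pair, and $\tau>0$ such that the Fourier coefficients of $g$, respectively $\phi$, are $O(e^{-\tau|m|})$. We first recall a standard fact.

\begin{lemma}\label{lem:total}
For every $q\ge1$ the map $T^q$ is uniquely ergodic.
\end{lemma}

\begin{proof}
If $T^q$ is not ergodic, then $T$ has an eigenfunction $h$ with $|h|=1$ whose eigenvalue is a $q$th root of unity other than $1$. In case (a), expanding in $y$, we may take $h=h_0(x)e(ly)$, and $l\ne0$ because $\alpha$ is irrational. In case (b) the eigenvalues of $T$ are simple, so $h$ is an eigenfunction of the flow with non-zero frequency. In both cases $h^q$ is non-constant and $T$-invariant, which is impossible.

Now let $\nu$ be a $T^q$-invariant probability measure. Its average over the maps $T^j$, $0\le j<q$, in case (a), or over the flow for times in $[0,q]$ in case (b), must be $\mu$. Since $\mu$ is ergodic for $T^q$, it is extremal, and so $\nu=\mu$.
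\end{proof}

The next lemma is a version of the Remez inequality. It plays the role that Nazarov's theorem has in \cite{KLR}.

\begin{lemma}\label{lem:remez}
Fix $B,U\ge1$ and $\delta>0$. Let $h$ be holomorphic on $|u|\le\rho$ with $|h|\le N^B$ there, where $\rho\to\infty$. If $E\subset[0,1]$ is a closed set of measure at least $\delta$, then
$$\max_{|u|\le U}|h(u)|\le N^{o(1)}\big(1+\max_E|h|\big).$$
\end{lemma}

\begin{proof}
Let $p$ be the Taylor polynomial of $h$ at $0$ of degree $l=\lceil(B+1)\log N/\log(\rho/U)\rceil$. Then $l=o(\log N)$, and $|h-p|\le2/N$ on $|u|\le U$ by Cauchy's estimates. Choose $u_0<\dots<u_l$ in $E$ with $u_j-u_i\ge(j-i)\delta/(l+1)$ for $i<j$. Lagrange interpolation gives
$$\max_{|u|\le U}|p|\le\max_E|p|\sum_{i=0}^l\frac{(2U(l+1)/\delta)^l}{i!\,(l-i)!}\le\Big(\frac{4eU}{\delta}\Big)^{l+1}\max_E|p|,$$
and the last factor in front of $\max_E|p|$ is $N^{o(1)}$.
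\end{proof}

\begin{proposition}\label{prop:model}
There are $\xi\in\R^d$ and a function $\delta_0(S)$, tending to $0$ as $S\to\infty$, with the following property. Fix $B\ge1$. For all large $N$ and every $z\in\T^d$ there are $w,\gamma\in\R^d$, $\theta>0$, $F\in C^\infty(\T^d)$ and a $1$-periodic function $\Psi:\R\to\R$ with $\Psi(0)=0$ such that
\begin{equation}\label{eq:model}
f(T^tz)=F\big(w+t\gamma+\Psi(\theta t)\xi\big)+O(1/N)\qquad(t\in\Z,\ |t|\le N^B).
\end{equation}
Moreover:
\begin{enumerate}
\item[(M1)] $\|F\|_\infty\ll1$, and $\|F\|_{C^j}\le N^{o(1)}$ for each fixed $j$;
\item[(M2)] $\sup_v\big|\frac1S\int_0^SF(v+s\xi)\,ds\big|\le\delta_0(S)+o(1)$ for each fixed $S\ge1$;
\item[(M3)] $\Psi$ is holomorphic on a strip $|\operatorname{Im}\zeta|\le K$, where $K\to\infty$, and $|\theta\Psi'|\le1$ there;
\item[(M4)] for given $N$, each of $\theta$ and $\osc\Psi$ varies with $z$ by at most a factor of $2$.
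\end{enumerate}
\end{proposition}

We call these data a \emph{model}. Note that (M3) gives
\begin{equation}\label{eq:size}
|\Psi(\zeta)|\le|\zeta|/\theta\ \text{ on the strip},\qquad\osc\Psi\le1/\theta .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:model} for skew products}
Write $z=(x,y)$. The second coordinate of $T^tz$ is
$$y+t\widehat g(0)+\sum_{m\ne0}\widehat g(m)e(mx)\frac{e(tm\alpha)-1}{e(m\alpha)-1}.$$
Put $C=\log\log N$. For $|t|\le N^B$ the terms with $|m|>C\log N$ contribute $O(1/N)$. Call a remaining $m$ \emph{fast} if $\|m\alpha\|>N^{-1/C}$, and \emph{slow} otherwise. The fast terms add up to $\psi(x+t\alpha)-\psi(x)$, where
$$\psi(x)=\sum_{m\text{ fast}}\frac{\widehat g(m)e(mx)}{e(m\alpha)-1},\qquad\|\psi\|_{C^j}\ll_jN^{1/C}.$$

If no $m$ is slow, put $\Psi=0$ and $\theta=1$. Otherwise, let $m,m'$ be slow and let $l,l'$ be the integers nearest to $m\alpha,m'\alpha$. Then $|ml'-m'l|<1$. So all the pairs $(m,l)$ are multiples of one primitive vector $(q,p)$, whose sign we choose so that $\theta=q\alpha-p>0$. As $\theta\le N^{-1/C}\to0$, we have $|q|\to\infty$. The slow terms add up to $\Psi(\theta t)$, where
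$$\Psi(\zeta)=\sum_{jq\text{ slow}}\widehat g(jq)e(jqx)\frac{e(j\zeta)-1}{e(j\theta)-1}.$$
In this sum $|e(j\theta)-1|\ge4|j|\theta$. Hence $|\theta\Psi'|\ll\sum_{j\ne0}e^{-\tau|jq|/2}=o(1)$ on the strip with $K=\tau|q|/4\pi$, which is (M3). Changing $x$ translates the argument of $\Psi$ and adds a constant, so (M4) holds.

Finally take $F(x',y')=f(x',y'+\psi(x'))$, $w=(x,y-\psi(x))$, $\gamma=(\alpha,\widehat g(0))$ and $\xi=(0,1)$. This gives \eqref{eq:model} and (M1). Since $l_2\ne0$, (M2) holds with $\delta_0(S)=1/S$.\qed

\subsection{Proof of Proposition~\ref{prop:model} for time changes}
Let $C=C(N)$ be the largest integer not exceeding $\log\log N$ for which the vectors \eqref{eq:res} lie on a line through the origin. Then $C\to\infty$ and $N^{-1/C}\to0$. Consider the non-zero $m$ with $\widehat\phi(m)\ne0$ and $|m|\le C\log N$. Call $m$ \emph{frozen} if $|m\cdot\omega|<N^{-C}$, \emph{fast} if $|m\cdot\omega|>N^{-1/C}$, and \emph{slow} otherwise. Put
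\begin{gather*}
\phi_0=1+\sum_{m\text{ frozen}}\widehat\phi(m)e(m\cdot z),\qquad
\phi_1(v)=\phi_0+\sum_{m\text{ slow}}\widehat\phi(m)e(m\cdot v),\\
\psi(v)=\sum_{m\text{ fast}}\frac{\widehat\phi(m)e(m\cdot v)}{2\pi i\,m\cdot\omega},\qquad
\widetilde\phi=\phi_1+\omega\cdot\nabla\psi .
\end{gather*}
The lengths of the frozen and slow vectors tend to infinity. Therefore $\phi_0=1+o(1)$, and $\phi_1=1+o(1)$ and $\widetilde\phi=\phi+o(1)$ uniformly on $\T^d$. Also $\|\psi\|_{C^j}\ll_jN^{1/C}$.

We have $T^tz=z+u\omega$, where $\int_0^u\phi(z+s\omega)\,ds=t$. For $|s|\ll N^B$, the functions $\phi$ and $\widetilde\phi$ differ by $O(N^{-B-1})$ at $z+s\omega$. So replacing $\phi$ by $\widetilde\phi$ in this equation changes $u$ by $O(1/N)$.

\emph{Removing the fast frequencies.} For $v\in\T^d$ define $\varrho=\varrho(v)$ by
\begin{equation}\label{eq:implicit}
\int_0^\varrho\phi_1(v+s\omega)\,ds+\psi(v+\varrho\omega)=0 .
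\end{equation}
The derivative of the left side in $\varrho$ is $\widetilde\phi(v+\varrho\omega)\asymp1$. Thus the solution is unique and $|\varrho|\ll\|\psi\|_\infty$. In this range of $\varrho$, each partial derivative of the left side of fixed order is at most $N^{o(1)}$. Implicit differentiation gives $\|\varrho\|_{C^j}\le N^{o(1)}$. So $F(v)=f(v+\varrho(v)\omega)$ satisfies (M1).

Define $u_1=u_1(t)$ by $\int_0^{u_1}\phi_1(z+s\omega)\,ds=t+\psi(z)$. By \eqref{eq:implicit}, the number $u=u_1+\varrho(z+u_1\omega)$ solves $\int_0^u\widetilde\phi(z+s\omega)\,ds=t$. Hence
\begin{equation}\label{eq:u1}
f(T^tz)=F(z+u_1(t)\omega)+O(1/N).
\end{equation}

We take $\xi=\omega$ and check (M2). Fix $v$ and put $u(s)=s+\varrho(v+s\omega)$. Differentiating \eqref{eq:implicit} along the line $v+s\omega$ gives $u'(s)\widetilde\phi(v+u(s)\omega)=\phi_1(v+s\omega)$. Consequently
$$\int_0^SF(v+s\omega)\,ds=\int_{u(0)}^{u(S)}(f\phi)(v+u\omega)\,du+o(S),\qquad u(S)-u(0)\asymp S .$$
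Since $\int f\phi=0$, (M2) follows from the unique ergodicity of the linear flow.

\emph{Inverting the slow part.} If no $m$ is slow, then $u_1(t)=u_1(0)+t/\phi_0$, and we put $\Psi=0$ and $\theta=1$. Otherwise the slow vectors are multiples of a primitive $m_0$ with $\theta_0=m_0\cdot\omega>0$, and $|m_0|\to\infty$. Write
$$\phi_1(v)=\phi_0\big(1+V'(m_0\cdot v)\big),$$
where $V$ is a real trigonometric polynomial of mean zero. The function $\phi_0V$ does not depend on $z$. Both $V$ and $V'$ are $o(1)$ on $|\operatorname{Im}\zeta|\le K+1$, where $K+1=\tau|m_0|/4\pi$.

Put $\theta=\theta_0/\phi_0$ and $y=m_0\cdot z+\theta_0u_1$. The equation for $u_1$ becomes $y+V(y)=\theta t+\zeta_0$, with a real constant $\zeta_0$. By the contraction principle, the equation $W(\zeta)=-V(\zeta+W(\zeta))$ defines a $1$-periodic holomorphic function $W=o(1)$ on $|\operatorname{Im}\zeta|\le K$, real on $\R$. It satisfies $W'=o(1)$ and $\osc W=\osc V$, and $\zeta\mapsto\zeta+W(\zeta)$ inverts $y\mapsto y+V(y)$. Thus
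$$u_1(t)=u_1(0)+\frac t{\phi_0}+\Psi(\theta t),\qquad\Psi(\zeta)=\frac{W(\zeta+\zeta_0)-W(\zeta_0)}{\theta_0}.$$
With $w=z+u_1(0)\omega$ and $\gamma=\omega/\phi_0$, formula \eqref{eq:u1} becomes \eqref{eq:model}. We have $\theta\Psi'=o(1)$, which is (M3). Both $\theta$ and $\osc\Psi=\osc(\phi_0V)/(\phi_0\theta_0)$ depend on $z$ only through $\phi_0=1+o(1)$, which gives (M4).\qed

\part{Equidistribution along polynomials}

\section{Number theoretic lemmas}\label{sec:nt}

Linear polynomials are covered by Lemma~\ref{lem:total}, so we fix $P$ of degree $k\ge2$. Replacing $z$ by $T^{P(0)}z$, we assume that $P(0)=0$. Let $\ell_P$ be the leading coefficient of $P$, and let $C_P$ be the sum of the absolute values of its coefficients.

We use two classical results. The first is Weyl's inequality, in the form given in \cite[Proposition 4.3]{GT}.

\begin{lemma}\label{lem:weyl}
For each $l\ge1$ there is $C_l\ge2$ with the following property. If $\alpha_0,\dots,\alpha_l\in\R$, $0<\delta<1/2$ and $|\E_{n\le L}e(\sum_j\alpha_jn^j)|\ge\delta$, then there is a positive integer $q\le\delta^{-C_l}$ with $\|q\alpha_j\|\le\delta^{-C_l}L^{-j}$ for $1\le j\le l$.
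\end{lemma}

The second is due to Vinogradov, Heilbronn and Danicic; see \cite{Ba}.

\begin{lemma}\label{lem:heil}
For each $j\ge1$ there is $c_j>0$ such that, for all $\alpha\in\R$ and $R\ge1$, some positive integer $r\le R$ satisfies $\|r^j\alpha\|\ll_jR^{-c_j}$.
\end{lemma}

Put $\sigma=1/C_k$. Call $\vartheta\in\R$ \emph{$(N,R)$-major} if $|\vartheta-b/r|\le RN^{-k}$ for some fraction with $1\le r\le R$. Lemma~\ref{lem:weyl}, applied to the leading coefficient, gives
\begin{equation}\label{eq:minor}
\E_{n\le N}e(\vartheta P(n))\ll R^{-\sigma}\qquad\text{if $\vartheta$ is not $(N,R)$-major.}
\end{equation}
Taking $R=r-1$ and $N$ a large multiple of $r$, we deduce that
\begin{equation}\label{eq:complete}
\G(b/r):=\E_{n\le r}e(bP(n)/r)\ll r^{-\sigma}\qquad\text{if }(b,r)=1 .
\end{equation}
Splitting $[1,N]$ into blocks of length $r$ gives, for $\vartheta=b/r+\beta$,
\begin{equation}\label{eq:major}
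\E_{n\le N}e(\vartheta P(n))=\G(b/r)\,\E_{n\le N}e(\beta P(n))+O\big(r(1+|\beta|N^k)/N\big).
\end{equation}

It is well known that an interval can be split into progressions on which a given polynomial phase is almost constant; see \cite{Go}. We need a variant in which the variation is also bounded from below.

\begin{lemma}\label{lem:part}
Let $L_0$ be a large integer, and let $p$ be a real polynomial of degree $k$ whose leading coefficient has absolute value $\asymp L_0^{-k}$. Then $\{1,\dots,L_0\}$ can be partitioned into progressions $\{n_0+ri:1\le i\le L\}$ with $L\ge L_0^{c}$, $c=c(k)>0$, on each of which
$$p(n_0+ri)\equiv\pi(i/L)\pmod1 .$$
Here $\pi(u)=\sum_{j\le k}\pi_ju^j$ is a real polynomial with $0\le\pi_0<1$ and $\max_{j\ge1}|\pi_j|\asymp1$.
\end{lemma}

\begin{proof}
Call a progression, parametrized by $1\le i\le L$, \emph{$j$-adapted} if on it $p\equiv\sum_{l\le k}\alpha_li^l\pmod 1$ with $\max_{l\ge j}|\alpha_l|L^l\asymp1$. The whole interval is $k$-adapted, and we want a partition into $1$-adapted progressions. It suffices to split a $(j+1)$-adapted progression of length $L$ into $j$-adapted ones whose lengths are at least a fixed power of $L$.

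By Lemma~\ref{lem:heil} there are $r\le L^{1/2}$ and $\delta\equiv r^j\alpha_j\pmod1$ with $|\delta|\ll L^{-c_j/2}$. On a subprogression $i=i_0+ri'$, $1\le i'\le L'$, we may take the new coefficients to be
$$\alpha'_l=r^l\sum_{m\ge l}\binom ml\alpha_mi_0^{m-l}\quad(l>j),\qquad
\alpha'_j=\delta+r^j\sum_{m>j}\binom mj\alpha_mi_0^{m-j}.$$
Since $|i_0|\le L$ and $rL'\le2L$, we get
\begin{equation}\label{eq:coef}
\alpha'_lL'^{\,l}=O(1)\quad(l>j),\qquad\alpha'_jL'^{\,j}=\delta L'^{\,j}+O(1).
\end{equation}
Let $C_0$ be a constant that is large compared with the implied constants in \eqref{eq:coef}.

If $|\delta|(L/r)^j\le2^jC_0$, we use the residue classes modulo $r$. For these $|i_0|<r$ and $L'=L/r+O(1)$. So $\alpha'_lL'^{\,l}=\alpha_lL^l+O(L^{-1/2})$ for $l>j$, and $\alpha'_jL'^{\,j}=O(1)$. The classes are therefore $j$-adapted.

Otherwise, we cut each class into pieces with lengths between $L^*$ and $2L^*$, where $L^*=\lceil(C_0/|\delta|)^{1/j}\rceil\gg L^{c_j/2j}$. Then $C_0\le|\delta|L'^{\,j}\le4^jC_0$, and the pieces are $j$-adapted by \eqref{eq:coef}.
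\end{proof}

\section{Large amplitude}\label{sec:large}

We define the \emph{amplitude at scale $N$} of a model to be
$$A=\begin{cases}\osc\Psi&\text{if }\theta\ge N^{-k},\\[2pt]
\max_{|u|\le4C_P}|\Phi''(u)|,\ \text{ where }\Phi(u)=\Psi(\theta N^ku),&\text{if }\theta<N^{-k}.\end{cases}$$
Maxima over sets such as $|u|\le4C_P$ are always taken over complex discs.

\begin{proposition}\label{prop:large}
Fix $\eta_0>0$. Suppose that $F$ and $\Psi$ satisfy {\rm(M1)--(M3)} and that $A\ge N^{\eta_0}$. Put $v(n)=w+P(n)\gamma+\Psi(\theta P(n))\xi$. Then $\E_{n\le N}F(v(n))=o(1)$.
\end{proposition}

The proof rests on two lemmas, in which we keep these hypotheses.

\begin{lemma}\label{lem:deriv}
There are constants $c>0$, $J>k$, $U\ge1$ and a partition of $\{1,\dots,N\}$ into progressions $\{n_0+ri:1\le i\le L\}$ with $L\ge N^c$ and $L^{J-1}\ge N^k$, on each of which
$$\Psi(\theta P(n_0+ri))=h(i/L).$$
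Here $h$ is real on the real axis and holomorphic on a disc $|u|\le\rho$, with $\rho\to\infty$. It satisfies $|h|\le N^{k+1}$ on this disc, $|h|\ll N^k$ on $|u|\le2$, and
\begin{equation}\label{eq:lower}
\max_{|u|\le U}|h^{(J)}(u)|\gg N^{\eta_0}.
\end{equation}
\end{lemma}

\begin{proof}
We take $\rho$ to be a small constant multiple of $\min(K,\log N)^{1/k}$. In both cases below, $h$ is built from a polynomial $\pi$ of degree at most $k$ with bounded coefficients. The holomorphy of $h$ and the upper bounds then follow from (M3) and \eqref{eq:size}.

\textbf{Case 1: $\theta\ge N^{-k}$.} By \eqref{eq:size} we have $N^{\eta_0/k}\le\theta^{-1/k}\le N$. Split $\{1,\dots,N\}$ into intervals of length $\asymp\theta^{-1/k}$, and apply Lemma~\ref{lem:part} to $\theta P$ on each of them. This gives progressions with $L\ge N^c$ on which $h=\Psi\circ\pi$. Fix $J>k$ with $c(J-1)\ge k$.

All norms on polynomials of degree at most $k$ are equivalent, so for $U\ge1$
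$$\max_{0\le u\le U}|\pi(u)-\pi_0|\gg\max_{j\ge1}|\pi_j|U^j\gg U .$$
Fix $U$ so that the left side exceeds $J+2$. Since $\Psi$ has period $1$, there are points $0\le u_0<\dots<u_J\le U$ at which $h$ equals $\max\Psi$ and $\min\Psi$ alternately. Let $h_*$ be the mean of these two values. In the divided difference
$$\sum_{i=0}^J\frac{h(u_i)-h_*}{\prod_{l\ne i}(u_i-u_l)}$$
all terms have the same sign, so its absolute value is at least $\frac12U^{-J}\osc\Psi$. It equals $h^{(J)}(u)/J!$ for some $u\in[0,U]$. This proves \eqref{eq:lower}.

\textbf{Case 2: $\theta<N^{-k}$.} We use the single progression $\{1,\dots,N\}$, with $c=1$, $J=k+1$, $\pi(u)=N^{-k}P(Nu)$ and $h=\Phi\circ\pi$. There is a constant $U\ge1$ such that, for $|y|\le4C_P+1$, the roots $u_1,\dots,u_k$ of $\pi(u)=y$ lie in $|u|\le U$. Let $H$ be the left side of \eqref{eq:lower}, and let $p$ be the Taylor polynomial of $h$ at $0$ of degree $k$. Then $h=p+O(H)$ on $|u|\le U$. Summing over the roots, with multiplicity, gives
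$$k\Phi(y)=\sum_{i=1}^kp(u_i)+O(H).$$
Only the constant term of $\pi(u)-y$ depends on $y$. By Newton's identities, the power sums of the roots of order at most $k$ are therefore affine functions of $y$. So $\Phi$ is within $O(H)$ of an affine function on $|y|\le4C_P+1$. Cauchy's estimate gives $A\ll H$, which is \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{lem:cancel}
There are constants $\vep,\kappa>0$ with the following property. For $h$ and $L$ as in Lemma~\ref{lem:deriv}, the set $\{1,\dots,L\}$ splits into good and bad intervals, such that the bad ones have total length $o(L)$ and, for each good interval $I$,
$$\E_{i\in I}\,e\big(\lambda h(i/L)+p(i)\big)\ll N^{-\kappa}.$$
This holds uniformly over real $\lambda$ with $N^{-\vep}\le|\lambda|\le N^\vep$ and real polynomials $p$ of degree at most $k$.
\end{lemma}

\begin{proof}
Put $\vep=\min\{c/4,\ \eta_0/(4J+8)\}$. Split $\{1,\dots,L\}$ into intervals $I=\{i_0+1,\dots,i_0+\ell\}$ with $\ell\asymp LN^{-\vep}$. Call $I$ bad if $|h^{(J)}|\le N^{\eta_0/2}$ throughout $I^*=[i_0/L,(i_0+\ell)/L]$. If the bad intervals had total length at least $\delta L$ for a fixed $\delta>0$, then Lemma~\ref{lem:remez}, applied to $h^{(J)}$, would contradict \eqref{eq:lower}. So their total length is $o(L)$.

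Let $I$ be good. Put $l=J+\lceil(k+2)/\vep\rceil$ and $\kappa=\vep/C_l$. Let $\sum_{j\le l}h_j(u-i_0/L)^j$ be the Taylor polynomial of $h$ at $i_0/L$. Since $|h|\ll N^k$ on $|u|\le2$, we have $h_j\ll N^k$. On $I^*$ this polynomial approximates $h$, and its $J$th derivative approximates $h^{(J)}$, with errors $O(N^{-2})$. So we may replace $h$ by it at a cost of $O(1/N)$.

The phase is now a polynomial in $i-i_0$. Since $J>k$, its coefficient of degree $j\ge J$ is $\lambda h_jL^{-j}$. This is $O(N^\vep/L)$, because $L^{J-1}\ge N^k$. Suppose that the average has absolute value at least $N^{-\kappa}$. Lemma~\ref{lem:weyl} gives $q\le N^\vep$ with
$$\|q\lambda h_jL^{-j}\|\le N^\vep\ell^{-j}\qquad(J\le j\le l).$$
The number inside the norm is $O(N^{2\vep-c})=o(1)$, so the norm is an absolute value. Hence $|h_j|(\ell/L)^j\le N^{2\vep}$ for $J\le j\le l$. It follows that
$$|h^{(J)}|\ll N^{2\vep}(L/\ell)^J\ll N^{(J+2)\vep}\le N^{\eta_0/4}$$
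on $I^*$. This is impossible for a good interval.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Fix $S\ge1$. For $0\le s\le S$ we have
$$F(v)-F(v+s\xi)=\sum_{m\in\Z^d}\widehat F(m)\big(1-e(s\,m\cdot\xi)\big)e(m\cdot v),$$
and $\sum_m(1+|m|)|\widehat F(m)|\le N^{o(1)}$ by (M1). Put $v=v(n)$ and average over a good interval of one of the progressions. There $m\cdot v(n)=\lambda h(i/L)+p(i)$, with $\lambda=m\cdot\xi$ and $\deg p\le k$.

The terms with $|\lambda|<N^{-\vep}$ contribute at most $N^{-\vep+o(1)}$, because of the factor $1-e(s\lambda)$. So do the terms with $|\lambda|>N^\vep$, because for them $|m|\gg N^\vep$. The remaining terms contribute at most $N^{-\kappa+o(1)}$, by Lemma~\ref{lem:cancel}. On the bad intervals we use $\|F\|_\infty\ll1$. Altogether
$$\E_{n\le N}F(v(n))=\E_{n\le N}F(v(n)+s\xi)+o(1),$$
uniformly for $0\le s\le S$. Averaging over $s$ and using (M2), we find that the left side has absolute value at most $\delta_0(S)+o(1)$. Since $S$ is arbitrary, the proposition follows.
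\end{proof}

\section{Small amplitude}\label{sec:small}

From now on
$$D=d+1,\qquad\eta=\frac{\sigma}{80kD(D+1)},\qquad a(t)=f(T^tz),$$
and models are taken from Proposition~\ref{prop:model} with $B=3k+1$. We call $z$ \emph{tame at scale $N$} if its model has amplitude $A\le N^\eta$. On $\Z^D$ we use the maximum norm.

\begin{lemma}\label{lem:tame}
Let $z$ be tame at scale $N$, and put $M=N^{2\eta}$. Then there are $\gamma^*\in\R^D$ and coefficients $c_m\ll1$ such that
\begin{equation}\label{eq:tame}
a(t)=\sum_{m\in\Z^D,\ |m|\le M}c_m\,e(t\,m\cdot\gamma^*)+O(1/N)\qquad(|t|\le2C_PN^k).
\end{equation}
\end{lemma}

\begin{proof}
We claim that in this range $\Psi(\theta t)=\beta t+\Psi^*(\theta^*t)$, where $\beta,\theta^*\in\R$ and $\Psi^*$ is real and $1$-periodic, with $\|\Psi^*\|_{C^j}\le N^{\eta+o(1)}$ for each fixed $j$.

If $\theta\ge N^{-k}$, then \eqref{eq:size} and Lemma~\ref{lem:remez} give $|\Psi|\le N^{\eta+o(1)}$ on $|\zeta|\le2$. By Cauchy's estimates we can take $\Psi^*=\Psi$. If $\theta<N^{-k}$, then $\Phi(u)-\Phi'(0)u\ll N^\eta$ on $|u|\le4C_P$. Multiply this function by a fixed smooth cutoff, equal to $1$ on $[-2C_P,2C_P]$ and supported in $(-3C_P,3C_P)$, and extend it with period $6C_P$. This proves the claim with $\theta^*=1/(6C_PN^k)$.

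Define $F^*(v,y)=F(w+v+\Psi^*(y)\xi)$ on $\T^d\times\T$, and $\gamma^*=(\gamma+\beta\xi,\theta^*)$. Then $a(t)=F^*(t\gamma^*)+O(1/N)$. Also $F^*$ is bounded and $\|F^*\|_{C^j}\le N^{j\eta+o(1)}$. Taking $j$ large, we see that its Fourier coefficients with $|m|>M$ have absolute sum $O(1/N)$.
\end{proof}

\subsection{Passing to a shorter average}
The construction of the modulus $q$ below is a simple abelian case of the factorization argument of \cite{GT}.

\begin{proposition}\label{prop:descent}
Let $z$ be tame at scale $N$. For every integer $N'\in[N^{1/4},N^{1/2}]$,
$$|\E_{n\le N}a(P(n))|\le\Delta(N')+O(N^{-2\eta}).$$
\end{proposition}

\begin{proof}
Put $R=M^{(D+1)/\sigma}=N^{1/(40kD)}$, so that $M\le R$ and $N'\ge R^{10kD}$. Let $\mathcal M$ be the set of $m$ in \eqref{eq:tame} for which $\vartheta_m=m\cdot\gamma^*$ is $(N',R)$-major. For $m\in\mathcal M$ write
$$\vartheta_m=\frac{b_m}{r_m}+\beta_m,\qquad(b_m,r_m)=1,\quad r_m\le R,\quad|\beta_m|\le RN'^{-k}.$$

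We first find a common multiple $q\ll R^{2D}$ of all the $r_m$. Let $m_1,\dots,m_s$ be a maximal linearly independent subset of $\mathcal M$. Let $j_0$ be the absolute value of a non-zero $s\times s$ minor of these vectors, with $j_0=1$ if $s=0$. By Cramer's rule, each $m\in\mathcal M$ satisfies $j_0m=\sum_ij_im_i$, where $j_0$ and the $j_i$ are integers of size $O(M^D)$. Hence
$$j_0\frac{b_m}{r_m}-\sum_{i=1}^sj_i\frac{b_{m_i}}{r_{m_i}}\ll M^DRN'^{-k}=o(R^{-D-1}).$$
The left side is a fraction with denominator at most $R^{D+1}$, so it vanishes. Thus $r_m$ divides $q=j_0r_{m_1}\cdots r_{m_s}$.

We claim that, for each $\vartheta=\vartheta_m$ with $|m|\le M$,
\begin{equation}\label{eq:product}
\E_{n\le N}e(\vartheta P(n))=\E_{l\le N/q}e(\vartheta P(ql))\cdot\E_{n\le N'}e(\vartheta P(n))+O(R^{-\sigma}).
\end{equation}
If $m\notin\mathcal M$, both sides are $O(R^{-\sigma})$ by \eqref{eq:minor}. So let $m\in\mathcal M$ and drop the index $m$. As $P(0)=0$ and $r\mid q$, we have $e(\vartheta P(ql))=e(\beta P(ql))$.

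Suppose that $|\beta|\le R^2N^{-k}$. The first factor on the right of \eqref{eq:product} is then $\E_{n\le N}e(\beta P(n))+O(qR^2/N)$. By \eqref{eq:major}, the second factor is $\G(b/r)+O(1/R)$. Another application of \eqref{eq:major} gives \eqref{eq:product}.

Suppose that $|\beta|>R^2N^{-k}$. Fractions with denominators at most $R$ are $R^{-2}$-separated, so $\vartheta$ is not $(N,R)$-major. The left side of \eqref{eq:product} is therefore $O(R^{-\sigma})$. If the first factor on the right exceeded $R^{-\sigma}$ in absolute value, Lemma~\ref{lem:weyl} would give $q'\le R$ with
$$\|q'\ell_P\beta q^k\|\ll R(q/N)^k .$$
Since $q'\ell_P\beta q^k\ll R^2q^kN'^{-k}=o(1)$, this would force $|\beta|\ll RN^{-k}$, a contradiction. This proves \eqref{eq:product}.

Multiply \eqref{eq:product} by $c_m$ and sum over $m$. Since $M^DR^{-\sigma}=1/M$, we obtain
$$\E_{n\le N}a(P(n))=\E_{l\le N/q}\,\E_{n\le N'}f\big(T^{P(n)}T^{P(ql)}z\big)+O(1/M),$$
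and the proposition follows.
\end{proof}

\subsection{The case in which all scales are tame}
Here we use the truncated singular series familiar from \cite{Bo}:
$$\nu_R(t)=\sum_{r\le R}\ \sum_{\substack{b\bmod r\\(b,r)=1}}\G(b/r)\,e(-bt/r).$$
It has at most $R^2$ terms, so $|\nu_R|\le R^2$.

\begin{proposition}\label{prop:alltame}
If every point is tame at every sufficiently large scale, then $\Delta(N)\to0$.
\end{proposition}

\begin{proof}
Put $R=N^{1/20}$ and $I_n=\{P(n)+1,\dots,P(n)+N\}$. We first show that, for all real $\vartheta$,
\begin{equation}\label{eq:dense}
\E_{n\le N}\E_{t\in I_n}\nu_R(t)e(\vartheta t)=\E_{n\le N}e(\vartheta P(n))+O(R^{-\sigma}).
\end{equation}
The left side equals
$$\sum_{b/r}\G(b/r)\,\E_{n\le N}e\big((\vartheta-b/r)P(n)\big)\,\E_{j\le N}e\big((\vartheta-b/r)j\big).$$
The terms with $\|\vartheta-b/r\|>N^{-1/2}$ contribute $O(R^2N^{-1/2})$, and at most one term remains. If none remains, then $\vartheta$ is not $(N,R)$-major and \eqref{eq:minor} applies. Otherwise write $\vartheta\equiv b/r+\beta\pmod 1$ with $|\beta|\le N^{-1/2}$. If $|\beta|\le RN^{-k}$, the average over $j$ is $1+O(R/N)$, and \eqref{eq:dense} follows from \eqref{eq:major}. If $|\beta|>RN^{-k}$, then neither $\vartheta$ nor $\beta$ is $(N,R)$-major, and both sides are $O(R^{-\sigma})$.

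The sum in \eqref{eq:tame} has $O(N^{\sigma/80})$ terms. So \eqref{eq:dense} gives
\begin{equation}\label{eq:dense2}
\E_{n\le N}a(P(n))=\E_{n\le N}\E_{t\in I_n}\nu_R(t)a(t)+o(1).
\end{equation}

Next let $Q$ be larger than a suitable constant, with $Q\le R$. We claim that, for every interval $I$ of $N$ integers,
\begin{equation}\label{eq:dyadic}
\E_{t\in I}\big(\nu_Q(t)-\nu_{Q/2}(t)\big)a(t)\ll Q^{-\sigma/2}.
\end{equation}
Split $I$ into intervals $I'$ with lengths between $N_1=\lceil Q^{10}\rceil$ and $2N_1$. For a real $\vartheta$, all but at most one of the fractions $b/r$ with $r\le Q$ satisfy $\|\vartheta-b/r\|\ge1/(2Q^2)$. Using \eqref{eq:complete} for the exceptional fraction, we get
$$\E_{t\in I'}\big(\nu_Q(t)-\nu_{Q/2}(t)\big)e(\vartheta t)\ll Q^{-\sigma}+Q^4/N_1\ll Q^{-\sigma}.$$
Apply Lemma~\ref{lem:tame} at scale $N_1$ to the point $T^{t_0}z$, where $t_0=\min I'$. It expresses $a$ on $I'$ as a sum of $O(Q^{\sigma/8})$ exponentials with bounded coefficients, with error $O(Q^{-10})$. This proves \eqref{eq:dyadic}.

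Fix a large $R_0$, and sum \eqref{eq:dyadic} over $Q=R,R/2,R/4,\dots$. At a cost of $O(R_0^{-\sigma/2})$, this replaces $\nu_R$ in \eqref{eq:dense2} by some $\nu_{Q_0}$ with $R_0\le Q_0<2R_0$. There are only finitely many such functions, and each is periodic. As $f$ has mean zero, Lemma~\ref{lem:total} shows that $\E_{t\in I_n}\nu_{Q_0}(t)a(t)=o(1)$, uniformly in $n$ and $z$. Hence $\limsup\Delta(N)\ll R_0^{-\sigma/2}$, and we let $R_0\to\infty$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorems~\ref{thm:skew} and~\ref{thm:flow}}
We must show that $\Delta(N)\to0$. By Proposition~\ref{prop:alltame}, we may assume that for infinitely many $N$ some point is not tame at scale $N$.

We first prove that $\liminf\Delta(N)=0$. Consider such an $N$ and such a point. We claim that its model satisfies
\begin{equation}\label{eq:strong}
\theta\ge N^{-2k},\qquad\osc\Psi\ge N^{\eta-o(1)}.
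\end{equation}
This is clear if $\theta\ge N^{-k}$. If $\theta<N^{-k}$, then
$$N^\eta<(\theta N^k)^2\max_{|\zeta|\le4C_P}|\Psi''(\zeta)|.$$
By (M3) the maximum is $O(1/\theta)$, which gives the first bound in \eqref{eq:strong}. The maximum also exceeds $N^\eta$. Cauchy's estimate and Lemma~\ref{lem:remez} with $E=[0,1]$ now give the second bound; the lemma applies because of \eqref{eq:size} and the first bound.

By (M4), the model of \emph{every} point then has $\theta\ge N^{-3k}$ and $\osc\Psi\ge N^{\eta/2}$. These models are valid for $|t|\le N^{3k+1}$, and their amplitude at scale $N^3$ is at least $(N^3)^{\eta/6}$. Proposition~\ref{prop:large}, applied with $N^3$ in place of $N$, shows that $\Delta(N^3)\to0$ along our sequence of $N$.

Now let $N$ be any large integer. Apply Proposition~\ref{prop:descent} to the tame points and Proposition~\ref{prop:large} to the others. We obtain a non-increasing function $\vep(N)\to0$ such that
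\begin{equation}\label{eq:rec}
\Delta(N)\le\max\big\{\vep(N),\ \Delta(N')+O(N^{-2\eta})\big\}\qquad(N^{1/4}\le N'\le N^{1/2}).
\end{equation}
Let $N_0$ be large and $N\ge N_0^2$. Replace $N$ by $\lfloor N^{1/2}\rfloor$ repeatedly until it lies in $[N_0^2,N_0^4]$, and then replace it by $N_0$. Each of these steps is allowed in \eqref{eq:rec}, and the errors add up to $O(N_0^{-2\eta})$. Therefore
$$\limsup_{N\to\infty}\Delta(N)\le\vep(N_0)+\Delta(N_0)+O(N_0^{-2\eta}).$$
Letting $N_0\to\infty$ along a sequence with $\Delta(N_0)\to0$ finishes the proof.\qed

\subsection{Proof of Corollary~\ref{cor:mix}}
We use the following theorem of Fayad \cite{Fa2}. Let $\alpha,\alpha'$ be irrationals whose convergents $p_j/q_j$ and $p'_j/q'_j$ satisfy
\begin{equation}\label{eq:fayad}
q'_j\ge e^{3q_j},\qquad q_{j+1}\ge e^{3q'_j}
\end{equation}
for all large $j$. Such pairs are obtained by choosing the partial quotients alternately. Then the special flow over the translation of $\T^2$ by $(\alpha,\alpha')$, under the roof function
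$$\varphi(x,y)=1+\sum_{j\ge2}\big(e^{-q_j}\cos(2\pi q_jx)+e^{-q'_j}\cos(2\pi q'_jy)\big),$$
is mixing. In particular the translation is ergodic, so $\omega=(\alpha,\alpha',1)$ has rationally independent coordinates.

Put $m_j=(q_j,0,-p_j)$, $m'_j=(0,q'_j,-p'_j)$ and $\chi(s)=2\pi is/(e(s)-1)$. Define
$$\phi(z)=1+\operatorname{Re}\sum_{j\ge2}\Big(e^{-q_j}\chi(m_j\cdot\omega)e(m_j\cdot z)+e^{-q'_j}\chi(m'_j\cdot\omega)e(m'_j\cdot z)\Big).$$
We have $|\chi(s)|\le\pi/2$ for $|s|\le1/2$, and $q_j,q'_j\ge j$. So $\phi$ is analytic and $\phi\ge1-\pi\sum_{j\ge2}e^{-j}>0$. Moreover $\int_0^1\phi((x,y,0)+s\omega)\,ds=\varphi(x,y)$. Thus the flow $\dot z=\omega/\phi(z)$ is isomorphic to Fayad's special flow, and its time-one map is mixing.

The non-zero frequencies of $\phi$ are $\pm m_j$ and $\pm m'_j$, with $|m_j\cdot\omega|\asymp1/q_{j+1}$ and $|m'_j\cdot\omega|\asymp1/q'_{j+1}$. By \eqref{eq:fayad}, for fixed $C$ and large $N$ the interval $[N^{-C},N^{-1/C}]$ contains at most one of these numbers. So $(\omega,\phi)$ has isolated resonances, and Theorem~\ref{thm:flow} applies.\qed

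\part{Counterexamples}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

As in the continuous examples of \cite{KLR}, we add coboundaries that prescribe the orbit at selected times. The gaps between consecutive $k$th powers allow us to keep $k-2$ derivatives.

Choose $\alpha$ whose convergents $p_j/q_j$ satisfy $q_{j+1}\ge e^{q_j}$, and choose $\beta$ such that $1,\alpha,\beta$ are rationally independent. Put $\theta_j=|q_j\alpha-p_j|$ and $N_j=\lfloor(2\theta_j)^{-1/k}\rfloor$. Below, $j$ runs over the integers larger than a suitable constant.

The points $s_{j,n}=q_jn^k\alpha\in\T$, for $N_j/2<n\le N_j$, are equal to $\pm\theta_jn^k$ with a sign depending only on $j$. They are therefore $\gg1/N_j$ apart, and at distance at least $2^{-k-2}$ from $0$. Fix a smooth function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$. Given numbers $b_{j,n}\in[0,1)$, let $H_j:\T\to\R$ be the sum of the bumps
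$$s\mapsto b_{j,n}\,\chi\big(q_jN_j(s-s_{j,n})\big),\qquad N_j/2<n\le N_j .$$
Their supports are disjoint, have total measure at most $2/q_j$, and avoid the set $\|s\|\le2^{-k-3}$. Put $h_j(x)=H_j(q_jx)$. By the mean value theorem,
$$\|h_j(\cdot+\alpha)-h_j\|_{C^{k-2}}\ll q_j^{k-2}\,\theta_j\,(q_jN_j)^{k-1}\ll q_j^{2k}/N_j ,$$
and the right side is summable. Hence
$$g(x)=\beta+\sum_j\big(h_j(x+\alpha)-h_j(x)\big)$$
belongs to $C^{k-2}(\T)$, whatever the numbers $b_{j,n}$ are.

By the Borel--Cantelli lemma, the sum $h=\sum_jh_j$ has finitely many non-zero terms almost everywhere. The map $(x,y)\mapsto(x,y-h(x))$ conjugates $T$ measurably to the rotation by $(\alpha,\beta)$. So $T$ is ergodic for Lebesgue measure, and hence uniquely ergodic by Furstenberg's theorem \cite{Fu}.

Since $h_j(0)=0$, the second coordinate of $T^t(0,0)$ is $t\beta+\sum_ih_i(t\alpha)$. Let $t=n^k$ with $N_j/2<n\le N_j$. For $i>j$ we have $\|q_it\alpha\|\le\theta_i/\theta_j\le2^{-k-3}$, so $h_i(t\alpha)=0$. Also $h_j(t\alpha)=b_{j,n}$. We may therefore choose the $b_{j,n}$, by induction on $j$, so that
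$$n^k\beta+\sum_{i<j}h_i(n^k\alpha)+b_{j,n}\equiv0\pmod1 .$$
Then, for every $j$, at least half of the points $T^{n^k}(0,0)$ with $n\le N_j$ lie on the circle $y=0$. The sequence is thus not equidistributed.\qed

\end{document}
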